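\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\def\norm#1{\|#1\|}
\def\jb#1{\langle#1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Dispersion generalized Benjamin-Ono equation]{Asymptotic stability in $L^2$ of sums of solitons for all subcritical dispersion generalized Benjamin-Ono equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the solitons of
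\[\partial_tu-D^\alpha\partial_xu+uu_x=0,\]
and their well separated sums ordered by speed, are orbitally and asymptotically stable under $L^2$ perturbations for every $1/2<\alpha<2$. This is the whole subcritical range. The perturbation may have infinite energy, and its local norm near the solitons is square integrable in time. The main new ingredient is that the linearized operator has no embedded eigenvalue for any $1/3<\alpha<2$. For $\alpha<1$ we deduce this from the Morse index of the ground state, by combining virial identities with the weights $x$ and $x^3$.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of real-valued solutions of the dispersion generalized Benjamin-Ono (or fractional KdV) equation
\begin{equation}\label{eq:dgBO}
\partial_tu-D^\alpha\partial_xu+uu_x=0,\qquad u(x,0)=u_0(x),\qquad x\in\R,
\end{equation}
where $D^\alpha$ has symbol $|\xi|^\alpha$. The values $\alpha=1$ and $\alpha=2$ give the integrable Benjamin-Ono and Korteweg-de Vries equations. After the change $u\mapsto-u(-x,t)$, this is the equation of Guo \cite{Guo}, whose parameter is our $\alpha-1$.

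Picard iteration in $H^s$ fails for $\alpha<2$ \cite{MST}. For $1\le\alpha\le2$, Guo \cite{Guo} obtained local well-posedness when $s>2-\alpha$, and hence global well-posedness in the energy space when $\alpha>4/3$. Global well-posedness in $L^2$ is due to Ionescu and Kenig \cite{IK} for $\alpha=1$ and to Herr, Ionescu, Kenig and Koch \cite{HIKK} for $1<\alpha<2$. Ai and Liu \cite{AL} reached negative indices. For $2/3<\alpha<1$, Molinet, Pilod and Vento \cite{MPV} proved global well-posedness in $H^s$ with $s>1-3\alpha/4$, which includes the energy space if $\alpha>4/5$.

Once solutions are global, one wants to know what they do. Smooth solutions conserve the $L^2$ norm and the energy
\[E(u)=\frac12\norm{D^{\alpha/2}u}_{L^2}^2-\frac16\int u^3dx.\]
The equation is invariant under $u\mapsto cu(c^{1/\alpha}x,c^{1+1/\alpha}t)$, so $L^2$ is subcritical exactly when $\alpha>1/2$. For $\alpha>1/3$ there are solitons $Q_c(x-ct)$, where $Q_c=cQ(c^{1/\alpha}\cdot)$ and $Q$ is the ground state of
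\begin{equation}\label{eq:Q}
D^\alpha Q+Q=\tfrac12Q^2.
\end{equation}
They are orbitally stable in the energy space for $\alpha>1/2$, conditionally on the Cauchy theory \cite{We,LPS,An}, and linearly unstable for $\alpha<1/2$ \cite{KS,An}. Eychenne \cite{Ey} constructed solutions that converge to a sum of solitons.

Asymptotic stability is known for the two integrable equations. For KdV it goes back to Pego and Weinstein \cite{PW} and to Martel and Merle \cite{MM}; see \cite{MMT} for sums of solitons and \cite{MV,MT} for $L^2$ perturbations. For the Benjamin-Ono equation it was proved by Kenig and Martel \cite{KM} in the energy space, and by Badreddine, Killip and Visan \cite{BKV} for multisolitons in $L^2$. Kenig and Martel point out that the one step of their proof which is not flexible is the analysis of the linearized flow, where they use the explicit formula for $Q$. For the $L^2$-critical nonlinearity, Kenig, Martel and Robbiano \cite{KMR} carried out this step for $\alpha$ close to $2$ by perturbation. We know of no published asymptotic stability theorem for \eqref{eq:dgBO} with $\alpha\ne1,2$.

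We work with \emph{admissible} solutions. These are weak solutions satisfying the inequality form of Kato's local smoothing identity (Definition \ref{def:adm}). They exist globally for every $u_0\in L^2$ and every $1/2<\alpha<2$, and they include the global solutions of \cite{Guo,IK,HIKK,MPV} (Proposition \ref{pexist}). Our main result is the following.

\begin{theorem}\label{thmmain}
Let $1/2<\alpha<2$, $N\ge1$ and $0<\beta<c_1^0<\dots<c_N^0$. There are $\delta_0,\ell_0,C>0$ with the following property. Let $0<\delta\le\delta_0$, $\ell\ge\ell_0$ and $y_{j+1}-y_j\ge\ell$ (put $\ell=\infty$ if $N=1$). Let $u$ be an admissible solution of \eqref{eq:dgBO} with
\[\Big\|u_0-\sum_{j=1}^NQ_{c_j^0}(\cdot-y_j)\Big\|_{L^2}\le\delta.\]
Then there are Lipschitz functions $c_j,\rho_j$ on $[0,\infty)$ such that the remainder $\eps=u-\sum_jQ_{c_j(t)}(\cdot-\rho_j(t))$ satisfies the following.

(a) One has
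\begin{multline*}
\sup_{t\ge0}\Big(\norm{\eps(t)}_{L^2}^2+\sum_j|c_j(t)-c_j^0|^2\Big)
+\sum_j\int_0^\infty\!\!\int_\R\frac{\eps(x,t)^2}{\jb{x-\rho_j(t)}^{5/4}}dxdt\\
\le C(\delta^2+\ell^{-1/2}).
\end{multline*}

(b) As $t\to\infty$, $c_j(t)$ has a limit $c_j^+$, the speed $\dot\rho_j(t)$ tends to $c_j^+$ outside a null set of times, and
\[\Big\|u(t)-\sum_jQ_{c_j^+}(\cdot-\rho_j(t))\Big\|_{L^2(x>\beta t)}\to0.\]
\end{theorem}

For $1\le\alpha<2$ this is a statement about the unique $L^2$ flow. For $\alpha<1$ we do not prove that admissible solutions are unique; the theorem holds for each of them. Stability in the energy space is a consequence.

\begin{corollary}\label{cor}
Suppose in addition that $u(t)\in H^{\alpha/2}$ and $E(u(t))\le E(u_0)$ for all $t\geq0$, as is the case for the energy space flow when $\alpha>4/5$. Then
\[\sup_{t\ge0}\norm{\eps(t)}_{H^{\alpha/2}}\le C\Big(\Big\|u_0-\sum_jQ_{c_j^0}(\cdot-y_j)\Big\|_{H^{\alpha/2}}+\ell^{-1/4}\Big),\]
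and $u(\cdot+\rho_j(t),t)\rightharpoonup Q_{c_j^+}$ in $H^{\alpha/2}$.
\end{corollary}

The proof rests on a spectral theorem, which also covers the critical and supercritical solitons. Let $L=D^\alpha+1-Q$.

\begin{theorem}\label{thmspec}
Let $1/3<\alpha<2$ and $\lambda\in\R\setminus\{0\}$. If $\psi\in L^2(\R;\C)$ and $\partial_xL\psi=i\lambda\psi$, then $\psi=0$.
\end{theorem}

Let us describe the ideas. Following Martel \cite{Ma} and Kenig and Martel \cite{KM}, we pass to the dual equation $Lv'=i\lambda v$ and write its virial identity with weight $x$. It says that $\jb{Lv,v}<0$. For $\alpha\ge1$ we show that this is incompatible with the orthogonality of $v$ to the scaling direction. That argument degenerates as $\alpha$ approaches $1/2$, so for $\alpha<1$ we use the weight $x^3$ as well. The two identities and a weighted inequality in frequency space show that $L$ is negative definite on the span of $v$ and $xv$. This is impossible, because $L$ has only one negative eigenvalue. No formula or numerical information about $Q$ is needed.

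The energy is not available in Theorem \ref{thmmain}, so the $L^2$ norm of $\eps$ has to be controlled through local decay. An almost monotonicity formula, in the spirit of \cite{MM,KM}, bounds the radiation that reaches a soliton from the right. Theorem \ref{thmspec} and a compactness argument, uniform in the time frequency, show that this radiation controls $\eps$ near the soliton. A continuity argument then closes the estimates, working from the rightmost soliton to the leftmost.

Section 2 fixes notation and defines admissible solutions. Theorem \ref{thmspec} is proved in Section 3 and turned into linear estimates in Section 4. Section 5 contains the proofs of Theorem \ref{thmmain} and Corollary \ref{cor}. They rely on the weighted energy estimates of Section 6, where admissible solutions are also constructed.

\section{Notation and Definitions}

We write $\jb x=(1+x^2)^{1/2}$ and $\jb{f,g}=\int f\bar g$, and $\norm\cdot$ is the $L^2$ norm. The Fourier transform is unitary. Dots denote time derivatives. We set
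\[\omega(\xi)=\xi(|\xi|^\alpha+1).\]
We use two elementary facts. First, by interpolation, if $f\in H^\infty$ and $\jb x^sf\in L^2$ with $s>0$, then $\jb x^{r}f^{(k)}\in L^2$ for all $k$ and all $r<s$. The same holds for pointwise decay. Second, by Hardy's inequality,
\begin{equation}\label{eq:div}
g\in H^r,\quad r\ge1,\quad g(\xi_0)=0\quad\Longrightarrow\quad g/(\xi-\xi_0)\in H^{r-1}.
\end{equation}

We take the following from Frank and Lenzmann \cite{FL}. For $1/3<\alpha<2$ the ground state $Q\in H^\infty$ is positive, even and decreasing in $|x|$, and $Q+|xQ'|\les\jb x^{-1-\alpha}$. The operator $L$ has exactly one negative eigenvalue, counted with multiplicity, and $\ker L=\mathrm{span}\{Q'\}$.

Put $W=-xQ'\ge0$ and $\Lambda Q=Q-W/\alpha=\partial_cQ_c|_{c=1}$. Differentiating and integrating \eqref{eq:Q} gives
\begin{equation}\label{eq:ids}
\begin{gathered}
L\Lambda Q=-Q,\qquad LQ''=(Q')^2,\\
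\int W=\int Q=\frac12\norm Q^2,\qquad\jb{\Lambda Q,Q}=\frac{2\alpha-1}{2\alpha}\norm Q^2.
\end{gathered}
\end{equation}
Let $\alpha>1/2$. Then $\jb{L\Lambda Q,\Lambda Q}<0$, so $L$ is nonnegative on the $L$-orthogonal complement of $\Lambda Q$, which is $Q^\perp$. Splitting $f$ along $\Lambda Q$ and $Q^\perp$ gives
\begin{equation}\label{eq:lower}
\jb{Lf,f}\ge-\frac{2\alpha}{2\alpha-1}\frac{|\jb{f,Q}|^2}{\norm Q^2}.
\end{equation}
If $f\perp Q$ and $\jb{Lf,f}=0$, then $Lf$ is a multiple of $Q$, and so $f$ is a multiple of $Q'$. Since $Q$ is a relatively compact perturbation of $D^\alpha+1$, we obtain the usual coercivity
\begin{equation}\label{eq:coer}
\jb{Lf,f}\gtrsim\norm f_{H^{\alpha/2}}^2\qquad\text{for }f\perp Q,Q'.
\end{equation}

Except in Section 3, we assume $1/2<\alpha<2$. Fix $s_0\in(3/2,1+\alpha)$ and let $q=\jb x^{-s_0}$. All $x$-derivatives of $Q_c$ and $\partial_cQ_c$ are $O(q)$, locally uniformly in $c$. We use the Hilbert norms
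\begin{align*}
\norm f_Y^2&=\int\jb x^{-3/2}|f|^2dx,\\
\norm f_{X_z}^2&=\int\jb{x-z}^{-5/4}\Big(|f(x)|^2+\int_{-1}^1\frac{|f(x+h)-f(x)|^2}{|h|^{1+\alpha}}dh\Big)dx.
\end{align*}
The embedding $X_0\subset Y$ is compact. We write $\norm\cdot_{-K}$ for the norm of the dual of $H_0^3(-K,K)$. For a Schwartz function $g$ one has $D^\alpha g=O(\jb x^{-1-\alpha})$, so $L$ maps $Y$ continuously into tempered distributions.

For $A\ge1$ let $\varphi_A$ increase from $0$ to $1$, with $\varphi_A'$ proportional to $\jb{x/A}^{-5/4}$. Let $k_\alpha>0$ be the constant such that $D^\alpha f=k_\alpha\,\mathrm{p.v.}\int(f(x)-f(y))|x-y|^{-1-\alpha}dy$. For a translate $\phi$ of $\varphi_A$ define
\begin{align*}
\cD_\phi(f)&=\frac{(1+\alpha)k_\alpha}2\iint\frac{\phi(x)-\phi(y)}{x-y}\frac{(f(x)-f(y))^2}{|x-y|^{1+\alpha}}dxdy,\\
\cK_\phi(f)&=\cD_\phi(f)+\int(D^\alpha\phi')f^2dx.
\end{align*}
By Lemma \ref{lemkato} below, $\cK_\phi(f)=-2\int\phi fD^\alpha f'$ for smooth $f$.

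\begin{definition}\label{def:adm}
A weakly continuous $u:[0,\infty)\to L^2$ is an \emph{admissible solution} if it solves \eqref{eq:dgBO} in distributions, satisfies $\norm{u(t)}\le\norm{u_0}$, and has the following property. For all $A\ge1$, all Lipschitz $z$ and all $t>0$, with $\phi(x,t)=\varphi_A(x-z(t))$, one has $\int_0^t\cD_\phi(u)<\infty$ and
\begin{equation}\label{eq:adm}
\int\phi u^2(t)+\int_0^t\cK_\phi(u)\le\int\phi u^2(0)+\int_0^t\!\!\int\Big(\phi_tu^2+\frac23\phi_xu^3\Big).
\end{equation}
\end{definition}

The cubic term is finite by \eqref{eq:cubic} below. For smooth solutions \eqref{eq:adm} is an equality.

\section{Absence of embedded eigenvalues}

In this section $1/3<\alpha<2$. Suppose that $\psi\ne0$ is as in Theorem \ref{thmspec}. By elliptic regularity $\psi\in H^\infty$. Pairing the equation with $Q$ gives $\psi\perp Q$. The function $v=(i\lambda)^{-1}L\psi\in H^\infty$ satisfies $v'=\psi$ and
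\begin{equation}\label{eq:dual}
Lv'=i\lambda v.
\end{equation}
This equation is invariant under $v(x)\mapsto\overline{v(-x)}$. We may therefore assume that $f=\widehat v$ is real and nonzero. In particular $|v|^2$ is even.

\begin{lemma}\label{lemdecay}
We have $f(0)=0$, and $\xi^kf\in H^2$ for all integers $k\ge0$.
\end{lemma}

\begin{proof}
This is a bootstrap in the manner of Agmon \cite{Ag}. Equation \eqref{eq:dual} reads
\[(\omega-\lambda)f=g,\qquad g=-i\widehat{Q\psi}.\]
Since $\psi\perp Q$ we have $g(0)=0$, and so $f(0)=0$. The function $\omega-\lambda$ has a single zero $\xi_0\ne0$, and it is simple. As $g$ is continuous and $f\in L^2$, we have $g(\xi_0)=0$.

Let $s_*=\sup\{s:\jb x^sv\in L^2\}\ge0$. Then $\xi^kg\in H^r$ for all $k$ and all $r<s_*+1+\alpha$. The function $(\xi-\xi_0)/(\omega-\lambda)$ is smooth away from $0$, has bounded derivatives for $|\xi|\ge1$, and is in $H^s$ near $0$ for $s<3/2+\alpha$. It is thus a multiplier on $H^s$ for $0\le s<3/2+\alpha$. By \eqref{eq:div}, $s_*\ge\min(s_*+\alpha,3/2+\alpha)$, which forces $s_*\ge3/2+\alpha$.

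Hence $\xi^kg\in H^3$ for all $k$, and \eqref{eq:div} gives the claim away from $0$. Near $0$ we use $g\in C^2$, $g(0)=0$ and $|\omega''|\les|\xi|^{\alpha-1}$ to see that $f$ is $C^1$ and $f''$ is bounded.
\end{proof}

Let $y=-ixv$, so that $\widehat y=f'$. Define
\[G_0=\int|\xi|^\alpha f^2,\qquad G_1=\int|\xi|^\alpha(f')^2,\qquad Z=\int|\xi|^{\alpha-2}f^2.\]
These are finite and positive. Integration by parts, with no boundary term at $0$ because $f(0)=0$, gives
\begin{equation}\label{eq:ibp}
\int|\xi|^\alpha\frac{ff'}\xi=\frac{1-\alpha}2Z,\qquad\int|\xi|^\alpha ff'=-\frac\alpha2\int|\xi|^\alpha\frac{f^2}\xi.
\end{equation}

\begin{lemma}\label{lemvirial}
The following identities hold:
\begin{align}
\jb{Lv,v}&=-\alpha G_0-\int W|v|^2,\label{eq:v1}\\
\jb{Ly,y}&=-\alpha G_1-\frac13\int W|y|^2-\frac{\alpha(1-\alpha^2)}3Z,\label{eq:v3}\\
\jb{Lv,y}&=\int|\xi|^\alpha ff'.\label{eq:v2}
\end{align}
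\end{lemma}

\begin{proof}
All integrations by parts below are justified by Lemma \ref{lemdecay}. By \eqref{eq:dual},
\[0=\mathrm{Re}\jb{Lv',xv}=-\frac12\int\omega'f^2+\frac12\int(xQ)'|v|^2.\]
Since $\omega'=(1+\alpha)|\xi|^\alpha+1$ and $(xQ)'=Q-W$, this is \eqref{eq:v1}. In the same way,
\begin{align*}
0=\mathrm{Re}\jb{xLv',x^2v}&=\int(\omega f)'f''+\frac12\int(x^3Q)'|v|^2\\
&=-\frac32\int\omega'(f')^2-\int\omega''ff'+\frac12\int(3Q-W)|y|^2.
\end{align*}
Here $\omega''=\alpha(1+\alpha)|\xi|^\alpha/\xi$, so \eqref{eq:ibp} gives $\int\omega''ff'=\frac12\alpha(1-\alpha^2)Z$. This proves \eqref{eq:v3}. Finally \eqref{eq:v2} follows from $\int ff'=0$ and $\int xQ|v|^2=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmspec}]
\emph{Case 1: $1\le\alpha<2$.} By \eqref{eq:dual} and \eqref{eq:ids},
\[i\lambda\jb{v,\Lambda Q}=\jb{v',L\Lambda Q}=-\jb{\psi,Q}=0.\]
Thus $\jb{v,W}=\alpha\jb{v,Q}$. The Cauchy-Schwarz inequality and \eqref{eq:ids} give
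\[\int W|v|^2\ge\frac{|\jb{v,W}|^2}{\int W}=2\alpha^2\frac{|\jb{v,Q}|^2}{\norm Q^2}.\]
Inserting this and \eqref{eq:lower} in \eqref{eq:v1}, we get
\[\alpha G_0\le\Big(\frac{2\alpha}{2\alpha-1}-2\alpha^2\Big)\frac{|\jb{v,Q}|^2}{\norm Q^2}\le0,\]
because $\alpha(2\alpha-1)\ge1$. This contradicts $G_0>0$.

\emph{Case 2: $1/3<\alpha<1$.} Let $h=f'-(1-\alpha)f/\xi$. By \eqref{eq:ibp},
\[\int|\xi|^\alpha h^2=G_1,\qquad\int|\xi|^\alpha hf=\frac{2-\alpha}\alpha\int|\xi|^\alpha ff'.\]
The Cauchy-Schwarz inequality and \eqref{eq:v2} now yield
\[|\jb{Lv,y}|\le\frac\alpha{2-\alpha}\sqrt{G_0G_1}<\alpha\sqrt{G_0G_1}.\]
On the other hand, \eqref{eq:v1} and \eqref{eq:v3} give $\jb{Lv,v}\le-\alpha G_0$ and $\jb{Ly,y}\le-\alpha G_1$. So the Gram matrix of $L$ on the pair $v,y$ is negative definite. Then $L$ has at least two negative eigenvalues, a contradiction.
\end{proof}

\section{Linear estimates}

The linearized flow, with the translation modulated out, is generated by
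\[\cA w=\partial_xLw+\frac{\jb{w,(Q')^2}}{\norm{Q'}^2}Q'.\]
We state the results for $c=1$. They hold with the same proofs for the operator $\cA_c$ built from $Q_c$ and $D^\alpha+c-Q_c$, since Theorem \ref{thmspec} can be rescaled. We first rule out modes that receive no radiation from the right.

\begin{lemma}\label{lemout}
Let $\lambda\in\R$ and $\psi\in Y$. If $\cA\psi=i\lambda\psi$, $\psi\perp Q,Q'$ and
\begin{equation}\label{eq:out}
\liminf_{z\to+\infty}\norm\psi_{L^2(z,z+1)}=0,
\end{equation}
then $\psi=0$.
\end{lemma}

\begin{proof}
Suppose first that $\lambda=0$. Then $L\psi+aQ$ is constant for some $a\in\C$. Let $\psi_1=(D^\alpha+1)^{-1}(Q\psi-aQ)\in H^\alpha$. The Fourier transform of $\psi-\psi_1\in Y$ is supported at $0$, so $\psi-\psi_1$ is a constant, and this constant vanishes by \eqref{eq:out}. Hence $L\psi=-aQ$ and $\psi\in\mathrm{span}\{\Lambda Q,Q'\}$. The orthogonality conditions give $\psi=0$.

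Let $\lambda\ne0$. After adding a multiple of $Q'$ to $\psi$, we have $\partial_xL\psi=i\lambda\psi$ and still \eqref{eq:out}. It suffices to show that this new function vanishes. Put $h=Q\psi\in L^1\cap L^2$, let $\omega(\xi_0)=\lambda$, and write
\[\frac\xi{\omega(\xi)-\lambda}=\frac\kappa{\xi-\xi_0}+n(\xi),\qquad\kappa=\frac{\xi_0}{\omega'(\xi_0)}\ne0.\]
The function $n$ is real and bounded. Define
\[\psi_1(x)=-i\kappa\int_x^\infty e^{i\xi_0(x-y)}h(y)dy+n(-i\partial_x)h.\]
Away from $\{0,\xi_0\}$, both $\widehat\psi$ and $\widehat\psi_1$ equal $\xi\widehat h/(\omega-\lambda)$. Since $\psi-\psi_1\in Y$, it follows that $\psi-\psi_1=b+b'e^{i\xi_0x}$ with constants $b,b'$. As $\norm{\psi_1}_{L^2(z,z+1)}\to0$ when $z\to+\infty$, condition \eqref{eq:out} gives $b=b'=0$. Consequently
\[0=\mathrm{Im}\int Q|\psi|^2=\mathrm{Im}\jb{\psi_1,h}=-\frac\kappa2\Big|\int e^{-i\xi_0y}h(y)dy\Big|^2.\]
Now $\psi\in L^\infty+L^2$ and $\jb xQ\in L^2\cap L^\infty$, so $\jb xh\in L^2$. Hardy's inequality then gives $\psi=\psi_1\in L^2$, and Theorem \ref{thmspec} applies.
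\end{proof}

\begin{proposition}\label{pobs}
Let $z_0=0$, $z_k\to+\infty$ and $\eta>0$. For all large integers $K$, every $w\in L^2(\R;L^2\cap X_0)$ with $w_t\in L^2(\R;H^{-3})$ satisfies
\begin{multline*}
\int\norm w_Y^2dt\le\eta\sum_{k=0}^K2^k\int\norm w_{X_{z_k}}^2dt\\
+K\int\big(\norm{w_t-\cA w}_{-K}^2+|\jb{w,Q}|^2+|\jb{w,Q'}|^2\big)dt.
\end{multline*}
\end{proposition}

\begin{proof}
The right side increases with $K$. By Plancherel's theorem in $t$, it suffices to find one $K$ such that, for all $\lambda\in\R$ and $\psi\in L^2\cap X_0$,
\[\norm\psi_Y^2\le\eta\sum_{k=0}^K2^k\norm\psi_{X_{z_k}}^2+K\big(\norm{i\lambda\psi-\cA\psi}_{-K}^2+|\jb{\psi,Q}|^2+|\jb{\psi,Q'}|^2\big).\]
If there is none, choose counterexamples $\lambda_K,\psi_K$ with $\norm{\psi_K}_Y=1$. Along a subsequence, $\psi_K\to\psi$ weakly in $X_0$ and strongly in $Y$. Then $\norm\psi_Y=1$, $\psi\perp Q,Q'$, and $\sum_k2^k\norm\psi_{X_{z_k}}^2\le1/\eta$. In particular \eqref{eq:out} holds.

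Moreover $i\lambda_K\psi_K\to\cA\psi$ in distributions. Since $\psi\ne0$, the numbers $\lambda_K$ converge to some $\lambda\in\R$, and $\cA\psi=i\lambda\psi$. This contradicts Lemma \ref{lemout}.
\end{proof}

Proposition \ref{pobs} does not exclude exponentially growing solutions. For that we use the energy at negative regularity.

\begin{lemma}\label{lembdd}
Let $w:[0,S]\to L^2$ be real and weakly continuous, with $w_t=\cA w$ and $w\perp Q,Q'$. Then $\norm{w(t)}_{H^{-2}}\le C\norm{w(0)}$, with $C$ independent of $S$.
\end{lemma}

\begin{proof}
For every $s$, the operator $1-\partial_xL:H^{s+1+\alpha}\to H^s$ is a compact perturbation of an invertible multiplier. A real element $\psi$ of its kernel is in $H^\infty$, is orthogonal to $Q$, and satisfies $\jb{L\psi,\psi}=\jb{L\psi,\partial_xL\psi}=0$. So $\psi$ is a multiple of $Q'$, and $\psi=\partial_xL\psi=0$. The operator is therefore invertible.

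Let $\tilde w=(1-\partial_xL)^{-1}w$. It is bounded in $H^{1+\alpha}$ and orthogonal to $Q$, and it solves $\tilde w_t=\partial_xL\tilde w+a(t)Q'$ with $a$ bounded. Hence $\jb{L\tilde w,\tilde w}$ is constant. By \eqref{eq:coer}, $\tilde w=p+b(t)Q'$ with $\norm{p(t)}_{H^{\alpha/2}}\les\norm{w(0)}$. Then $w=(1-\partial_xL)p+bQ'$. The first term is $O(\norm{w(0)})$ in $H^{-2}$, and the condition $w\perp Q'$ bounds $b$.
\end{proof}

\section{Proof of Theorem \ref{thmmain}}

Constants in this section may depend on $\alpha,N,\beta$ and the $c_j^0$. Put $\Delta=\delta^2+\ell^{-1/2}$. Given parameters $c_j,\rho_j$, write
\begin{gather*}
R_j=Q_{c_j}(\cdot-\rho_j),\qquad\Lambda R_j=(\partial_cQ_c)|_{c=c_j}(\cdot-\rho_j),\qquad R=\sum_jR_j,\\
\eps=u-R,\qquad\eps_j=\eps(\cdot+\rho_j),\qquad e_j=\norm{\eps_j}_Y,\\
d=\min_j(\rho_{j+1}-\rho_j),\qquad\iota=d^{-3/2},
\end{gather*}
with $\iota=0$ if $N=1$. For $j\ne k$ we have
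\[q(x-\rho_j)q(x-\rho_k)\les\iota\,\big(q(x-\rho_j)+q(x-\rho_k)\big).\]

\medskip
\noindent\emph{Step 1: Modulation.} We impose $\jb{\eps,R_j}=\jb{\eps,R_j'}=0$ for all $j$. The Jacobian of these conditions in $(c_j,\rho_j)_j$ is diagonal, with entries $-\jb{\Lambda R_j,R_j}$ and $\norm{R_j'}^2$, up to an error $O(\norm\eps+\iota)$. By \eqref{eq:ids} it is invertible when this error is small. At $t=0$ we obtain parameters with
\[\norm{\eps(0)}+|c_j(0)-c_j^0|+|\rho_j(0)-y_j|\les\delta.\]
Since $u$ is Lipschitz in time with values in $H^{-3}$, the implicit function theorem continues them as Lipschitz functions. By orthogonality,
\[\norm{\eps(t)}^2=\norm{u(t)}^2-\norm{R(t)}^2\le H(t):=\norm{u_0}^2-\norm{R(t)}^2.\]
The function $H$ is continuous, and $H(0)=\norm{\eps(0)}^2$. Fix a small $\theta_0>0$. Let $[0,T_*)$ be the maximal interval on which the parameters exist and satisfy $H<\theta_0^2$, $|c_j-c_j^0|<\theta_0$ and, if $N\geq2$, $d>\ell/2$.

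The remainder solves
\begin{equation}\label{eq:eps}
\begin{gathered}
\eps_t=\partial_x\big(D^\alpha\eps-R\eps-\tfrac12\eps^2\big)+F,\\
F=\sum_j\big((\dot\rho_j-c_j)R_j'-\dot c_j\Lambda R_j\big)-\partial_x\sum_{j<k}R_jR_k.
\end{gathered}
\end{equation}
Let $m=\sum_j(|\dot c_j|+|\dot\rho_j-c_j|)$. Differentiating the orthogonality conditions and using $LQ'=0$, $LQ''=(Q')^2$, we find for almost every $t$
\begin{align*}
\dot c_j\jb{\Lambda R_j,R_j-\eps}&=\tfrac12\jb{\eps^2,R_j'}+O(\iota+\iota m),\\
(\dot\rho_j-c_j)\big(\norm{R_j'}^2-\jb{\eps,R_j''}\big)&=\jb{\eps,(R_j')^2}-\tfrac12\jb{\eps^2,R_j''}\\
&\qquad-\dot c_j\jb{\eps,(\Lambda R_j)'}+O(\iota+\iota m).
\end{align*}
It follows first that $m\les1$, and then that
\begin{equation}\label{eq:mod}
|\dot c_j|+\Big|\dot\rho_j-c_j-\frac{\jb{\eps,(R_j')^2}}{\norm{R_j'}^2}\Big|\les e_j^2+\iota.
\end{equation}
If $\theta_0$ and $\Delta$ are small, there is thus $\nu>0$ with $\dot\rho_1\ge\beta+\nu$ and $\dot\rho_{j+1}-\dot\rho_j\ge\nu$. So $d\ge\ell-1+\nu t$ and $\int_0^{T_*}\iota\les\Delta$. Define
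\[B(t)=\Delta+\sum_j\int_0^te_j^2.\]
Integrating \eqref{eq:mod}, and using $\norm R^2=\sum_j\norm{Q_{c_j}}^2+O(\iota)$, we obtain
\begin{equation}\label{eq:B}
H(t)+\sum_j|c_j(t)-c_j(0)|\les B(t),\qquad\dot B\les B.
\end{equation}
If $T_*<\infty$, one of the inequalities defining $T_*$ must become an equality there, so $B(T_*)\gtrsim\theta_0^2$.

Write $\cA_j=\cA_{c_j^0}$. We translate \eqref{eq:eps} by $\rho_j$ and use \eqref{eq:mod}, \eqref{eq:B}. For $|x|\le K$, the quantities $\dot\rho_j-c_j^0$ and $R(\cdot+\rho_j)-Q_{c_j^0}$ are $O_K(B^{1/2})$. Also $\norm{\eps_j^2}_{L^1(-K,K)}\les_Ke_j^2$, and the other solitons contribute $O_K(\iota)$ to $F$. Therefore, for each $K$ and as long as $B\le1$,
\begin{equation}\label{eq:res}
\norm{\partial_t\eps_j-\cA_j\eps_j}_{-K}+|\jb{\eps_j,Q_{c_j^0}}|+|\jb{\eps_j,Q_{c_j^0}'}|\le C_K(B^{1/2}e_j+\iota).
\end{equation}

Finally we quote the energy estimate, Proposition \ref{penergy} below. It provides a weight $\varphi=\varphi_A$ and a nonincreasing function $\varpi:\R\to(0,1]$ with $\varpi(+\infty)=0$. For every Lipschitz $z$ with $\dot z\ge\beta/2$ and every $t<T_*$,
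\begin{multline}\label{eq:energy}
\int\varphi(x-z(t))\eps^2(t)+\int_0^t\norm\eps_{X_z}^2\\
\les\int\varphi(x-z(0))\eps^2(0)+\sum_i\int_0^t\varpi(z-\rho_i)(e_i^2+\iota).
\end{multline}

\medskip
\noindent\emph{Step 2: A bound on intervals of fixed length.} Fix $M,S,K\ge1$, and suppose that
\begin{equation}\label{eq:boot}
T<T_*,\qquad B(T)\le M\Delta.
\end{equation}
By \eqref{eq:B}, if $\Delta$ is small in terms of $M$ and $S$, then $T+S<T_*$ and $B(T+S)\le e^{CS}B(T)$. We claim that if $\Delta$ is small in terms of $M,S,K$, then
\begin{equation}\label{eq:ahead}
\norm{\eps_j(t)}_{-K}^2\le C_0B(T)\qquad\text{for }T\le t\le T+S,
\end{equation}
where $C_0$ does not depend on $M,S,K$.

To see this, take any sequence of solutions and times satisfying \eqref{eq:boot} with $\Delta\to0$. The functions $B(T)^{-1/2}\eps_j(T+\cdot)$ are bounded in $L^\infty(0,S;L^2)$. By \eqref{eq:res} they are uniformly Lipschitz in time in each norm $\norm\cdot_{-K'}$. A subsequence converges, uniformly on $[0,S]$ in each of these norms, to a weakly continuous function $w$.

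We have $B(T+S)\to0$ and $\iota/B(T)^{1/2}\les\ell^{-5/4}\to0$. So \eqref{eq:res} shows that $w_t=\cA_jw$ and $w\perp Q_{c_j^0},Q_{c_j^0}'$. By \eqref{eq:B}, $\norm{w(0)}\les1$. Lemma \ref{lembdd} bounds $\norm{w(t)}_{H^{-2}}$ independently of $M,S,K$, and the claim follows by contradiction.

\medskip
\noindent\emph{Step 3: The a priori estimate.} Assume \eqref{eq:boot}. Constants in this step do not depend on $M$ or $S$, and $o(1)$ denotes a quantity that tends to $0$ with $\Delta$ when $M,S$ are fixed. Let $\zeta$ equal $1$ on $[0,T]$, decrease linearly to $0$ on $[T,T+S]$, and vanish afterwards. Put
\[I_j=\int_0^{T+S}\zeta^2e_j^2\,dt<\infty.\]
Choose $z_0=0$ and $0\le z_k\to\infty$ with $\varpi(z_k)\le4^{-k}$. Apply \eqref{eq:energy} with $z=\rho_j+z_k$, multiply by $-\partial_t(\zeta^2)\ge0$, and integrate in $t$. This gives, with $C_1$ independent of $k$,
\begin{equation}\label{eq:flux}
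\int\zeta^2\norm{\eps_j}_{X_{z_k}}^2dt\le C_1\Big(\Delta+4^{-k}I_j+\sum_{i>j}I_i+\varpi(\ell/2)\sum_{i<j}I_i\Big).
\end{equation}

Take $\eta=1/(4C_1)$, and fix $K$ so that Proposition \ref{pobs} holds for $\cA_1,\dots,\cA_N$. We apply it to $w=\min(t,1)\zeta(t)\eps_j(t)$, extended by zero to $t<0$. The error terms are estimated as follows.
\begin{itemize}
\item The cutoff on $[0,1]$ costs $O(\Delta)$, since $B(1)\les\Delta$.
\item The term $\dot\zeta\eps_j$ contributes $O(B(T)/S)$, by \eqref{eq:ahead}.
\item The remaining terms contribute $o(1)I_j+O(\Delta)$, by \eqref{eq:res}.
\end{itemize}
Together with \eqref{eq:flux} and $\eta C_1\sum_k2^{-k}\le1/2$, this yields
\[I_j\le\frac12I_j+C\Big(\Delta+\frac{B(T)}S+\sum_{i>j}I_i\Big)+o(1)\sum_iI_i.\]
The system is triangular up to $o(1)$. Solving it downward from $j=N$, we obtain
\[B(T)\le\Delta+\sum_jI_j\le C_2\Big(\Delta+\frac{B(T)}S\Big)\]
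for small $\Delta$, where $C_2\ge1$ is independent of $M$ and $S$.

Now choose $S=2C_2$ and $M=4C_2$, and then $\delta_0$ and $1/\ell_0$ small. We have shown that \eqref{eq:boot} implies $B(T)\le M\Delta/2$ and $T+S<T_*$. Since $B$ is continuous and $B(0)=\Delta$, we conclude that $T_*=\infty$ and
\begin{equation}\label{eq:global}
\sum_j\int_0^\infty e_j^2\,dt\les\Delta.
\end{equation}
Part (a) follows from \eqref{eq:B}, \eqref{eq:global}, and \eqref{eq:energy} with $z=\rho_j$.

\medskip
\noindent\emph{Step 4: Convergence.} By \eqref{eq:mod} and \eqref{eq:global}, $\dot c_j$ is integrable, so $c_j(t)$ has a limit $c_j^+$. Apply \eqref{eq:energy} with $z(t)=a+\beta t/2$. For $t\ge2a/\beta$ we have $\varphi(x-z(t))\ge1/2$ on $x>\beta t$. Thus
\[\limsup_{t\to\infty}\int_{x>\beta t}\eps^2(t)\les\int\varphi(x-a)\eps^2(0)+\sum_i\int_0^\infty\varpi\Big(a+\frac{\beta t}2-\rho_i\Big)(e_i^2+\iota)dt.\]
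By dominated convergence, the right side tends to $0$ as $a\to\infty$. Hence $\norm{\eps(t)}_{L^2(x>\beta t)}\to0$. Since $\rho_j(t)-\beta t\to\infty$, it follows that $e_j(t)\to0$, and \eqref{eq:mod} gives $\dot\rho_j\to c_j^+$. This proves part (b). \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\delta$ to be the $L^2$ distance in the hypothesis of Theorem \ref{thmmain}, letting $\delta\downarrow0$ if that distance is zero. We have $D^\alpha R-R^2/2=-\sum_jc_jR_j-\sum_{j<k}R_jR_k$ and $\eps\perp R_j$. Therefore
\[E(u)=\sum_jE(Q_{c_j})+\frac12\norm{D^{\alpha/2}\eps}^2+O\big(\iota+\norm\eps^2+\norm\eps\,\norm\eps_{H^{\alpha/2}}^2\big),\]
where we used $H^{\alpha/2}\subset L^4$. Compare the times $t$ and $0$. By \eqref{eq:B} and \eqref{eq:global}, $|c_j(t)-c_j(0)|+\norm{\eps(t)}^2\les\Delta$. Hence $\norm{\eps(t)}_{H^{\alpha/2}}^2\les\norm{\eps(0)}_{H^{\alpha/2}}^2+\Delta$, which gives the stated bound. The weak convergence follows from this bound and part (b).
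\end{proof}

\section{Energy Estimates}

Weighted $L^2$ estimates of this kind go back to Kato \cite{Ka}. For nonlocal dispersion see \cite{GV,KM,KMR}. We give a direct derivation that applies to rough solutions.

\begin{lemma}\label{lemkato}
Let $\phi=\varphi_A(\cdot-z)$, and let $f\in L^2$ be real with $\cD_\phi(f)<\infty$.

(a) For real $g\in H^\infty$, the symmetric bilinear form associated with $\cK_\phi$ satisfies
\[\cK_\phi(f,g)=\jb{f,D^\alpha\partial_x(\phi g)-\phi D^\alpha\partial_xg}.\]

(b) We have $|D^\alpha\phi'|\le CA^{-\alpha}\phi'$ with $C$ independent of $A$, and $\norm f_{X_z}^2\les_A\cD_\phi(f)+\int\phi'f^2$.

(c) For every $\gamma>0$,
\begin{equation}\label{eq:cubic}
\int\phi'|f|^3\le\norm f\Big(\gamma\cD_\phi(f)+C_\gamma\int\phi'f^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
(a) For $\tau>0$ let $J_\tau(x)=k_\alpha(x^2+\tau^2)^{-(1+\alpha)/2}$ and $D_\tau g=(\int J_\tau)g-J_\tau*g$. The symbol of $D_\tau$ increases to $|\xi|^\alpha$ as $\tau\to0$. The kernel
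\[k_\tau(x,y)=-J_\tau'(x-y)(\phi(x)-\phi(y))\]
is symmetric and nonnegative, and $\int k_\tau(x,y)dy=J_\tau*\phi'(x)$. Hence
\[D_\tau\partial_x(\phi g)-\phi D_\tau\partial_xg=(D_\tau\phi')g+\int k_\tau(x,y)(g(x)-g(y))dy.\]
Pair with $f$ and symmetrize the double integral. As $\tau\to0$, $k_\tau$ increases to $(1+\alpha)k_\alpha\frac{\phi(x)-\phi(y)}{x-y}|x-y|^{-1-\alpha}$. Dominated convergence gives (a).

(b) The singular integral formula gives $|D^\alpha\jb x^{-5/4}|\les\jb x^{-1-\alpha}\le\jb x^{-5/4}$, and the first bound follows by scaling. For the second, note that $\phi'(x)$, $\phi'(y)$ and $\frac{\phi(x)-\phi(y)}{x-y}$ are comparable when $|x-y|\le1$, uniformly in $A\ge1$.

(c) Since $\alpha>1/2$, the embedding $H^{\alpha/2}(I)\subset L^4(I)$ is compact on a unit interval $I$. So
\[\int_I|f|^3\le\norm f\,\norm f_{L^4(I)}^2\le\norm f\Big(\gamma\iint_{I\times I}\frac{(f(x)-f(y))^2}{|x-y|^{1+\alpha}}+C_\gamma\int_If^2\Big).\]
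Multiply by $\sup_I\phi'$, sum over $I=[n,n+1]$, and rename $\gamma$.
\end{proof}

\begin{proposition}\label{penergy}
In the setting of Step 1 of Section 5, if $A$ is large and $\theta_0$ is small, then \eqref{eq:energy} holds with $\varphi=\varphi_A$ and
\[\varpi(s)=\sup_{x\in\R}\varphi(x-s)\jb x^{3/2-s_0}.\]
\end{proposition}

\begin{proof}
Since $s_0>3/2$, the function $\varpi$ is nonincreasing, at most $1$, and tends to $0$ at $+\infty$. The proof uses only \eqref{eq:eps}, \eqref{eq:mod} and $\norm\eps\le\theta_0$. Let $\phi=\varphi(x-z(t))$. We claim that
\begin{multline}\label{eq:epskato}
\int\phi\eps^2(t)+\int_0^t\cK_\phi(\eps)\le\int\phi\eps^2(0)\\
+\int_0^t\!\!\int\Big((\phi_t+\phi_xR-\phi R_x)\eps^2+\frac23\phi_x\eps^3+2\phi F\eps\Big).
\end{multline}
For a smooth solution this is an equality, obtained by multiplying \eqref{eq:eps} by $2\phi\eps$.

In general, write $\int\phi u^2=\int\phi\eps^2+\int\phi(2R\eps+R^2)$. The last integral is Lipschitz in $t$, and its derivative is computed exactly from the weak form of \eqref{eq:eps}. The terms $\cK_\phi(\eps)$ and $\int\phi_x\eps^3$ appear with the same coefficients in \eqref{eq:adm} and \eqref{eq:epskato}. By Lemma \ref{lemkato}(a), all other terms are polynomials of degree at most two in $\eps$ that are continuous on $L^2$. So the algebra is the same as for smooth functions, and subtracting the exact identity from \eqref{eq:adm} gives \eqref{eq:epskato}.

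We have $\phi_t\le-\frac\beta2\phi_x$. Choose $A$ so that $|D^\alpha\phi_x|\le\frac\beta8\phi_x$. By \eqref{eq:cubic}, we may then choose $\theta_0$ so that
\[\frac23\int\phi_x|\eps|^3\le\frac12\cD_\phi(\eps)+\frac\beta8\int\phi_x\eps^2.\]
This leaves $\frac12\cD_\phi(\eps)+\frac\beta4\int\phi_x\eps^2\gtrsim\norm\eps_{X_z}^2$ under the time integral on the left of \eqref{eq:epskato}.

For the remaining terms we use $\phi_x\les\phi$ and
\[\phi(x)q(x-\rho_i)\le\varpi(z-\rho_i)\jb{x-\rho_i}^{-3/2}.\]
By \eqref{eq:mod}, $|F|\les\sum_i(e_i+\iota)q(x-\rho_i)$. Hence
\[\int\big(\phi_xR+\phi|R_x|\big)\eps^2+\int\phi|F\eps|\les\sum_i\varpi(z-\rho_i)(e_i^2+\iota),\]
and \eqref{eq:energy} follows.
\end{proof}

It remains to show that Theorem \ref{thmmain} applies to all data in the stated $L^2$ neighborhood.

\begin{proposition}\label{pexist}
Let $1/2<\alpha<2$. Every real $u_0\in L^2$ has an admissible solution. Moreover, a function which, for every $T$, is a limit in $C([0,T];L^2)$ of solutions in $C([0,T];H^\infty)$ is admissible.
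\end{proposition}

\begin{proof}
Take $u_{0,n}\in H^\infty$ converging to $u_0$ in $L^2$. Let $u_n$ solve \eqref{eq:dgBO} with these data and with $n^{-1}\partial_x^2u_n$ added on the right side. By standard parabolic theory $u_n$ is smooth and global, and $\norm{u_n(t)}\le\norm{u_{0,n}}$. By Lemma \ref{lemkato}(a), $u_n$ satisfies \eqref{eq:adm} with the extra term $n^{-1}\int_0^t\int\phi_{xx}u_n^2$ on the right. Taking $z$ constant and using \eqref{eq:cubic} with $\gamma$ small, we get for each $T$
\[\sup_n\sup_{z\in\R}\int_0^T\norm{u_n}_{X_z}^2dt<\infty.\]
Also $\partial_tu_n$ is bounded in $L^\infty_tH^{-3}$. By the Arzel\`a-Ascoli and Aubin-Lions theorems, a subsequence converges to some $u$, weakly in $L^2$ uniformly on $[0,T]$, and strongly in $L^2(0,T;L^4(I))$ for every unit interval $I$. So $u$ is a weakly continuous distributional solution with $\norm{u(t)}\le\norm{u_0}$.

The quantities
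\[\int_0^T\!\!\int_I|u_n-u|^3\le\sup_t\norm{u_n-u}\int_0^T\norm{u_n-u}_{L^4(I)}^2dt\]
tend to $0$ and are bounded uniformly in $I$. The weights $\phi_t$, $\phi_x$ and $D^\alpha\phi_x$ are $O(\jb x^{-5/4})$ on $[0,T]$, so the terms of \eqref{eq:adm} containing them converge. The terms $\int\phi u^2(t)$ and $\int_0^t\cD_\phi(u)$ are lower semicontinuous. Thus $u$ satisfies \eqref{eq:adm}. The same argument without viscosity proves the second statement.
\end{proof}

The global solutions of \cite{Guo,IK,HIKK,MPV} are limits of smooth solutions, by continuity of the flow map. They are therefore admissible.

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa 2 (1975).

\bibitem{AL} A. Ai, G. Liu, The dispersion generalized Benjamin-Ono equation, arXiv:2407.01472.

\bibitem{An} J. Angulo Pava, Stability properties of solitary waves for fractional KdV and BBM equations, Nonlinearity 31 (2018).

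\bibitem{BKV} R. Badreddine, R. Killip, M. Visan, Asymptotic stability of Benjamin-Ono multisolitons in $L^2(\R)$, arXiv:2606.12951.

\bibitem{Ey} A. Eychenne, Asymptotic $N$-soliton-like solutions of the fractional Korteweg-de Vries equation, Rev. Mat. Iberoam. 39 (2023).

\bibitem{FL} R. L. Frank, E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\R$, Acta Math. 210 (2013).

\bibitem{GV} J. Ginibre, G. Velo, Smoothing properties and existence of solutions for the generalized Benjamin-Ono equation, J. Differential Equations 93 (1991).

\bibitem{Guo} Z. Guo, Local well-posedness for dispersion generalized Benjamin-Ono equations in Sobolev spaces, arXiv:0812.1825.

\bibitem{HIKK} S. Herr, A. D. Ionescu, C. E. Kenig, H. Koch, A para-differential renormalization technique for nonlinear dispersive equations, Comm. Partial Differential Equations 35 (2010).

\bibitem{IK} A. D. Ionescu, C. E. Kenig, Global well-posedness of the Benjamin-Ono equation in low-regularity spaces, J. Amer. Math. Soc. 20 (2007).

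\bibitem{KS} T. Kapitula, A. Stefanov, A Hamiltonian-Krein (instability) index theory for KdV-like eigenvalue problems, arXiv:1210.6005.

\bibitem{Ka} T. Kato, On the Cauchy problem for the (generalized) Korteweg-de Vries equation, Adv. Math. Suppl. Stud. 8 (1983).

\bibitem{KM} C. E. Kenig, Y. Martel, Asymptotic stability of solitons for the Benjamin-Ono equation, Rev. Mat. Iberoam. 25 (2009).

\bibitem{KMR} C. E. Kenig, Y. Martel, L. Robbiano, Local well-posedness and blow-up in the energy space for a class of $L^2$ critical dispersion generalized Benjamin-Ono equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).

\bibitem{LPS} F. Linares, D. Pilod, J.-C. Saut, Remarks on the orbital stability of ground state solutions of fKdV and related equations, arXiv:1503.03084.

\bibitem{Ma} Y. Martel, Linear problems related to asymptotic stability of solitons of the generalized KdV equations, SIAM J. Math. Anal. 38 (2006).

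\bibitem{MM} Y. Martel, F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, Arch. Ration. Mech. Anal. 157 (2001).

\bibitem{MMT} Y. Martel, F. Merle, T.-P. Tsai, Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations, Comm. Math. Phys. 231 (2002).

\bibitem{MV} F. Merle, L. Vega, $L^2$ stability of solitons for KdV equation, Int. Math. Res. Not. (2003).

\bibitem{MT} T. Mizumachi, N. Tzvetkov, $L^2$-stability of solitary waves for the KdV equation via Pego and Weinstein's method, RIMS K\^oky\^uroku Bessatsu B49 (2014).

\bibitem{MPV} L. Molinet, D. Pilod, S. Vento, Low regularity well-posedness of nonlocal dispersive perturbations of Burgers' equation, arXiv:2506.17801.

\bibitem{MST} L. Molinet, J.-C. Saut, N. Tzvetkov, Ill-posedness issues for the Benjamin-Ono and related equations, SIAM J. Math. Anal. 33 (2001).

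\bibitem{PW} R. L. Pego, M. I. Weinstein, Asymptotic stability of solitary waves, Comm. Math. Phys. 164 (1994).

\bibitem{We} M. I. Weinstein, Existence and dynamic stability of solitary wave solutions of equations arising in long wave propagation, Comm. Partial Differential Equations 12 (1987).

\end{thebibliography}

\end{document}
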